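\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bfR}{\mathbb{R}}
\newcommand{\bfC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Second order estimates without the rank condition]
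{Second order estimates for symmetric functions of partial Laplacians
without the rank condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
George, Guan and Qiu proved interior and global second order estimates for
equations on Hermitian manifolds defined by symmetric functions of partial
Laplacians, under a rank condition which forces uniform ellipticity. We prove
Pogorelov type and global estimates without that condition. The right hand side
may depend on the gradient arbitrarily, and the $(1,1)$ form added to the complex
Hessian may depend on it concavely. The results cover every elementary symmetric
function of the sums of $K$ eigenvalues, hence the real and complex $k$-Hessian
equations for all $k$. For arbitrary gradient terms on both sides we extend the
purely interior estimate to nonuniformly elliptic equations, with a sharp
exponent, and we find the exact range of a parameter left open in their work.

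{\em Mathematical Subject Classification (MSC2020):} 35B45, 35J60, 32W20, 58J05.
\end{abstract}

\maketitle

\section{Introduction}

The solution of the Gauduchon conjecture by Sz\'ekelyhidi-Tosatti-Weinkove
\cite{STW} rests on a second order estimate for an equation which involves the
sums of $n-1$ eigenvalues of a complex Hessian, as well as the gradient of the
unknown function. George-Guan-Qiu \cite{GGQ} placed it in the family
\begin{equation}\label{eq}
 f\big(\Lambda(\fg[u])-\beta\Lambda'(\fg[u])\big)=\psi[u],\qquad
 \fg[u]=\ddbar u+X[u],
\end{equation}
on a Hermitian manifold $(M^n,\omega)$. Here $X[u]=X(z,u,du)$ is a real $(1,1)$
form and $\psi[u]=\psi(z,u,du)$ is a function, both $C^2$ in their arguments. An
integer $1\le K\le n-1$ is fixed and $N=\binom nK$. If $\lambda$ denotes the
eigenvalues of $\fg[u]$ with respect to $\omega$, the vectors
$\Lambda,\Lambda'\in\bfR^N$ have components
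\[ \Lambda_I=\sum_{i\in I}\lambda_i,\qquad \Lambda'_I=\sum_{i\notin I}\lambda_i,
   \qquad I\subset\{1,\dots,n\},\ |I|=K . \]
The main case is $\beta=0$, and we always take $\beta<K/(n-K)$.

Let $\Gamma_k\subset\bfR^N$ be the G{\aa}rding cone of the elementary symmetric
function $\sigma_k$. Throughout, $f$ is smooth, symmetric and concave, with
$f_I\ge0$, in an open symmetric convex cone $\Gamma$ with
$\Gamma_N\subset\Gamma\subset\Gamma_1$. We put
\[ F(\lambda)=f(\Lambda-\beta\Lambda'),\qquad
   \Gamma_F=\{\lambda\in\bfR^n:\Lambda-\beta\Lambda'\in\Gamma\}. \]
The bound on $\beta$ gives $\sum\lambda_i>0$ in $\Gamma_F$. A function $u$ is
{\em admissible} if $\lambda(\fg[u])\in\Gamma_F$. By a solution we mean an
admissible solution such that, for fixed constants $\psi_0,\psi_1$,
\begin{equation}\label{levels}
 \sup_{\partial\Gamma}f<\psi_0\le\psi[u]\le\psi_1 .
\end{equation}

The main results of \cite{GGQ} are the interior estimate
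$\sup_{B_{r/2}}|\partial\bar\partial u|\le C/r^2$ and its global counterpart.
They assume
\begin{equation}\label{growth}
 \sum f_I\Lambda_I\ge-C_0\sum f_I\ \text{ in }\Gamma,\qquad
 \lim_{t\to\infty}f(t\one)>\psi_1,
\end{equation}
where $C_0\ge0$ and $\one=(1,\dots,1)$. They also assume a {\em rank condition}:
the tangent cones at infinity to the level sets of $f$ have rank at least
$N(n-K)/n+1$ in the sense of Guan-Nie \cite{GN}. As shown in \cite{GGQ}, the
equation is then uniformly elliptic: $F_i\ge c\sum F_j$. For $f=\sigma_k^{1/k}$
the rank condition says that $k\le\binom{n-1}{K-1}$. It excludes the equation of
\cite{STW} and, when $K=1$, every $k\ge2$.

Our purpose is to go beyond uniform ellipticity. We replace \eqref{growth} and
the rank condition by the following.

\begin{definition}
Let $m\ge1$. We say that $F$ satisfies $(H_m)$ if there is $c_0>0$ such that
\begin{equation}\label{H}
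 (1+|\lambda|)F_i\ge c_0,\qquad (1+|\lambda|)^mF_i\ge c_0\sum_jF_j,
 \qquad 1\le i\le n,
\end{equation}
at every $\lambda\in\Gamma_F$ with $\psi_0\le F(\lambda)\le\psi_1$.
\end{definition}

We call $X$ {\em concave in the gradient} if
$p\mapsto X_{i\bar j}(z,u,p)\xi^i\bar\xi^j$ is concave for every $\xi$. Any linear
dependence on $du$ is of this kind. A {\em comparison function} for $u$ is a
function $\ul u\in C^2$ such that
\begin{equation}\label{comp}
 \lambda\big(\ddbar\ul u+X(z,u,d\ul u)\big)\in\mathcal K
\end{equation}
for a compact set $\mathcal K\subset\Gamma_F$. It need not be a subsolution. If
$X$ does not depend on $u$ itself, any admissible function on a compact domain
will do.

The {\em known data} are $F,\psi_0,\psi_1$, the domain and its metric, a bound for
$|u|_{C^1}$, and the $C^2$ norms of $X$ and $\psi$ for bounded $(u,du)$. When a
comparison function occurs, they include $\mathcal K$ and a bound for
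$|\ul u|_{C^1}$. We write $\nabla^2u$ for the full real Hessian.

\begin{theorem}\label{th-pog}
Assume $(H_m)$ for some $m$, and let $X$ be concave in the gradient. Let
$\Omega\Subset M$ be a domain and $u\in C^3(\Omega)\cap C^1(\bar\Omega)$ a solution
of \eqref{eq}. Let $\ul u\in C^2(\bar\Omega)$ be a comparison function with
$\ul u\le u$ on $\partial\Omega$. Then for every $\epsilon>0$,
\[ |\nabla^2u|\le C\quad\text{on }\{\ul u-u\ge\epsilon\}, \]
where $C$ depends only on $\epsilon$ and the known data.
\end{theorem}

\begin{theorem}\label{th-global}
Assume $(H_m)$ for some $m$, and let $X$ be concave in the gradient. Let $\bar M$
be compact with smooth, possibly empty, boundary. Let $u\in C^3(\bar M)$ be a
solution of \eqref{eq} which has a comparison function $\ul u\in C^2(\bar M)$.
Then
\[ \max_{\bar M}|\nabla^2u|\le C, \]
where $C$ depends only on the known data and a bound for
$\max_{\partial M}|\nabla^2u|$.
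\end{theorem}

Neither theorem restricts the way $\psi$ depends on the gradient, and
Theorem~\ref{th-global} imposes no boundary condition on $\ul u$. For the
elementary symmetric functions we obtain the whole range.

\begin{corollary}\label{cor}
Let $f=\sigma_k^{1/k}$ and $\beta=0$. Theorems~\ref{th-pog} and \ref{th-global}
hold for all $1\le K\le n-1$ and all $1\le k\le N$.

In particular, let $\Omega$ be a bounded smooth domain in $\bfC^n$ or $\bfR^n$,
and form $\Lambda$ from the complex or the real Hessian respectively. If
$u\in C^3(\bar\Omega)$ is admissible and
\begin{equation}\label{sigmak}
 \sigma_k(\Lambda)=\psi(x,u,Du)>0,
\end{equation}
then $\max_{\bar\Omega}|D^2u|$ is bounded in terms of the known data and
$\max_{\partial\Omega}|D^2u|$. If $u=0$ on $\partial\Omega$, then $|D^2u|$ is
bounded on $\{u\le-\epsilon\}$ in terms of $\epsilon$ and the known data alone.
\end{corollary}

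For $K=1$ in $\bfR^n$, a global estimate for \eqref{sigmak} was asked for by
Guan-Li-Li \cite[Remark 3.5]{GLL}, together with its analogue for curvature
equations. The case $k=2$ and the case of convex solutions were treated by
Guan-Ren-Wang \cite{GRW}, and $k=n-1,n-2$ by Ren-Wang \cite{RW1,RW2}. Recently Yan
\cite{Yan} reached the range $k\ge n/2$; see also Yang \cite{Yang} and Zhou
\cite{Zhou}. To our knowledge the range $3\le k<n/2$ was open. In the complex
case, Phong-Picard-Zhang \cite{PPZ} proved the estimate on closed manifolds for
solutions with eigenvalues in $\Gamma_{k+1}$, and Chu-Huang-Zhu \cite{CHZ} treated
$k=2$. Further work in this direction is in \cite{DL,Dong1,DZ}. For real partial
Laplacians we refer to Chu-Jiao \cite{CJ} ($K=n-1$) and Dong \cite{Dong2} ($k=N$,
$K\ge n/2$). Estimates for general $f$, under structural conditions on the
gradient terms, are due to Guan-Nie \cite{GN}.

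Theorem~\ref{th-pog} has the form of the estimate of Chou-Wang \cite{CW} for real
Hessian equations with $\psi=\psi(x,u)$. For the complex Monge-Amp\`ere equation,
interior estimates were obtained recently by Chen-Hu-Sheng \cite{CHS} under a
convexity type assumption, and by Hu-Sheng \cite{HS} under a quadratic lower
bound. The comparison function cannot be omitted, since $k$-Hessian equations with
smooth positive $\psi=\psi(z)$ have singular solutions; see \cite{JLZ}.

When $m=1$ we need neither a comparison function nor the concavity of $X$.

\begin{theorem}\label{th-int}
Assume $(H_1)$, and let $X$ and $\psi$ be arbitrary. If $u\in C^3(\bar B_r)$
solves \eqref{eq} in a geodesic ball $B_r\Subset M$, then
$\sup_{B_{r/2}}|\nabla^2u|\le C$, where $C$ depends only on $r$ and the known
data.
\end{theorem}

The exponent $1$ in the first inequality of \eqref{H} is sharp.
Theorems~\ref{th-pog} and \ref{th-int} both fail, for any $\delta>0$, if
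\eqref{H} is replaced by $(1+|\lambda|)^{1+\delta}F_i\ge c_0(1+\sum F_j)$. Nor can
the concavity of $X$ be dropped from Theorem~\ref{th-pog}. See
Section~\ref{sec-ex}.

It is asked in \cite{GGQ}, for $K=n-1$, how large $\beta$ may be in the interior
estimate, and what happens in the limiting case. We answer this for all $K$. Let
$v_\beta\in\bfR^N$ have $\binom{n-1}{K-1}$ components equal to $1$ and the others
equal to $-\beta$, and set
\[ \beta_\Gamma=\sup\{\beta:v_\beta\in\Gamma\}\in[0,K/(n-K)]. \]

\begin{theorem}\label{th-beta}
Assume \eqref{growth}.
\begin{enumerate}
\item[(i)] If $\beta<\beta_\Gamma$, then for arbitrary $X$ and $\psi$ every $C^3$
solution in $\bar B_r$ satisfies $\sup_{B_{r/2}}|\nabla^2u|\le C/r$. Here
$r\le1$, the ball lies in a fixed compact set, and $C$ is independent of $r$.
\item[(ii)] If $\Gamma\ne\Gamma_1$, then $\beta_\Gamma<K/(n-K)$ and the interior
estimate fails for $\beta=\beta_\Gamma$. More precisely, there is a smooth $X$ on
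flat $\bfC^n$ for which \eqref{eq}, with $\psi\equiv\psi_0$, has a family of smooth
solutions which is locally bounded in $C^1$ and has $\partial\bar\partial u(0)$
unbounded.
\item[(iii)] If $f=\sigma_k^{1/k}$ with $k\ge2$, then Theorems~\ref{th-pog} and
\ref{th-global} still hold for $\beta=\beta_\Gamma$.
\end{enumerate}
\end{theorem}

The hypotheses of \cite{GGQ} imply $\beta_\Gamma>0$ (Remark~\ref{rem-rank}), so
(i) contains their interior estimate. The uniform ellipticity behind (i) is in
essence Yuan's theorem on cones of type 2 \cite{Yuan}. For $K=n-1$ and
$\Gamma=\Gamma_k$ one finds $\beta_\Gamma=(n-k)/k$. Thus, for $k\ge2$, the
threshold for the operator $\sigma_k(\Delta u\,\omega-b\,\ddbar u+\chi[u])$ is
$b=n/k$.

Our proofs use no concavity inequality special to $\sigma_k$, and the equation is
differentiated only once. We show that $\ul u-u$ has no local maximum on the set
where the Hessians of a sequence of solutions blow up. At such a maximum we first
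prove that the gradients do not oscillate (Proposition~\ref{prop-simple}). This is
the step which disposes of the gradient dependence of $\psi$. We then obtain a
$C^{1,\alpha}$ bound for every $\alpha<1$, and finally a $C^2$ bound.

Several ingredients have precedents. The barrier $\ul u-u$ is used as in Guan
\cite{Guan} and Sz\'ekelyhidi \cite{Sz}. The two point maximum principle is in the
spirit of Ishii-Lions \cite{IL} and of Krylov's quasiderivatives, and the variable
scale in it recalls the regularizations of Kiselman and Demailly. Unitary
invariance was used to estimate real Hessians in \cite{GMYZ}. The last step
parallels the theorem of Jin-Liu-Zhang \cite{JLZ}, who found the sharp exponent
$\alpha$ for flat $k$-Hessian equations with $\psi=\psi(z)$.

Since we argue by compactness, the constants are not explicit. In particular we do
not claim that the bound in Theorem~\ref{th-global} is linear in
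$\max_{\partial M}|\nabla^2u|$. We do not treat curvature equations.

The paper is arranged as follows. Section~\ref{sec-ell} verifies $(H_m)$ in the
cases above. Section~\ref{sec-tay} contains the local computations. The interior
estimates are proved in Section~\ref{sec-C2} and the global one in
Section~\ref{sec-bd}. The counterexamples are in Section~\ref{sec-ex}.

\section{Ellipticity}\label{sec-ell}

The linear map $\lambda\mapsto\Lambda-\beta\Lambda'$ sends each coordinate vector
$e_i$ to a permutation of $v_\beta$, and sends $\one$ to a positive multiple of
$\one$.

\begin{lemma}\label{lem-unif}
Assume \eqref{growth}. Then $Df\cdot\mu\ge0$ in $\Gamma$ for all
$\mu\in\bar\Gamma$. If moreover $\beta<\beta_\Gamma$, then
$F_i\ge c(1+\sum F_j)$ on $\{F\le\psi_1\}$ for some $c>0$.
\end{lemma}

\begin{proof}
For $\mu\in\Gamma$ and $t\ge0$ let $\mu_t=\mu+t(\mu+C_0\one)$. Since
$\mu_t+C_0\one=(1+t)(\mu+C_0\one)$, the function $f(\mu_t)$ is nondecreasing by
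\eqref{growth}. By concavity,
$Df(\Lambda)\cdot(\mu_t-\Lambda)\ge f(\mu)-f(\Lambda)$. Letting $t\to\infty$ gives
$Df(\Lambda)\cdot(\mu+C_0\one)\ge0$. Replacing $\mu$ by its large multiples proves
the first assertion.

If $\beta<\beta_\Gamma$ then $v_\beta\in\Gamma$, so $e_i-c\one\in\Gamma_F$ for
some $c>0$. Hence $F_i\ge c\sum F_j$. For a fixed large $t$ we also have
$t\sum F_j\ge\sum F_j(t-\lambda_j)\ge F(t\one)-\psi_1>0$.
\end{proof}

\begin{lemma}\label{lem-sigma}
If $f=\sigma_k^{1/k}$ and $\beta\le\beta_\Gamma$, then $(H_k)$ holds.
\end{lemma}

\begin{proof}
We use G{\aa}rding's theorem \cite{Ga}: for $\mu\in\Gamma_k$ and
$v\in\bar\Gamma_k$ there are $r_l\ge0$ with
$\sigma_k(\mu+tv)=\sigma_k(\mu)\prod_{l=1}^k(1+tr_l)$. As
$v_\beta\in\bar\Gamma_k$, the polynomial $P=F^k$ satisfies
$P(\lambda+te_i)=P(\lambda)\prod(1+tr_l)$ for $\lambda\in\Gamma_F$. The line
$\lambda+te_i$ meets $\partial\Gamma_F$, where $P=0$, at some
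$t\in[-\sum\lambda_j,0)$. So $\max r_l\ge1/\sum\lambda_j$ and
\[ F_i=\frac Fk\sum r_l\ge\frac{F}{k\sum\lambda_j}. \]
On the other hand, $F_j=P_j/(kF^{k-1})\le C|\lambda|^{k-1}$ when $F\ge\psi_0>0$.
\end{proof}

\begin{remark}
Condition $(H_1)$ does not imply uniform ellipticity. Take $K=1$, $\beta=0$ and
$f=\sigma_2/\sigma_1+\log\sigma_1$ on $\Gamma_1$. Then
$f_i=\frac12|\lambda/\sigma_1-e_i|^2+1/\sigma_1$. On $\{\psi_0\le f\le\psi_1\}$
both $1/\sigma_1$ and $|\lambda|/\sigma_1$ are bounded, so $(H_1)$ holds. But each
level set contains points $(t,-s,\dots,-s)$ with $t\to\infty$ and $s=O(\log t)$,
and along them $f_1\to0$ while $f_2\to1$.
\end{remark}

\section{Inequalities for the Taylor remainder}\label{sec-tay}

We treat two cases together:
\begin{enumerate}
\item[(A)] $(H_m)$ holds and $X$ is concave in the gradient. We set $\nu=1$.
\item[(B)] $(H_1)$ holds and $X$ is arbitrary. We set $\nu=1+\sum F_i$.
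\end{enumerate}

We work in a holomorphic chart, regarded as a ball in $\bfR^{2n}$ with complex
structure $J$. The symbol $D$ denotes real coordinate derivatives, and
$S:S'=\tr(SS')$. Real $(1,1)$ forms are identified with symmetric matrices
commuting with $J$, so that $\ddbar u$ corresponds to $\frac12(D^2u+J^TD^2u\,J)$.
Let $g(x)$ correspond to $\omega$. For a symmetric matrix $S$, let $G(S,g)$ be the
value of $F$ at the eigenvalues of the form $\frac12(S+J^TSJ)$ with respect to
$g$. The equation becomes
\[ G(S(x),g(x))=\psi[u](x),\qquad S=D^2u+X[u]. \]
The function $G$ is concave in $S$ \cite{CNS}, and
\begin{equation}\label{inv}
 G(P^TSP,P^TgP)=G(S,g)\quad\text{for invertible $P$ commuting with $J$.}
\end{equation}

Define
\[ a=\frac1\nu\frac{\partial G}{\partial S},\qquad
   b^k=a:X_{p_k}-\frac{\psi_{p_k}}\nu,\qquad \cL=a:D^2+b\cdot D, \]
\[ T=1+\tr a,\qquad Q=\tr\big(a(D^2u)^2\big). \]
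The matrix $a$ is positive definite and commutes with $J$. Let $a_*$ be its least
eigenvalue. We write $|\xi|_a^2=\xi^Ta\xi$ for vectors and $|A|_a^2=\tr(AaA^T)$
for matrices. Note that $|D^2u\,\xi|_a^2\le|\xi|^2Q$ and $|b|\le CT$, and that
$T\le C$ in case (B). From \eqref{H} and $Q\ge a_*|D^2u|^2$ we get
\begin{equation}\label{ell}
 |D^2u|+a_*^{-1}\le C(1+Q),\qquad T\le Ca_*(1+|D^2u|)^m .
\end{equation}
Since $\sum\lambda_i>0$, we also have
\begin{equation}\label{subh}
 g^{-1}:D^2u\ge-C .
\end{equation}

Let $\dot g$ be a symmetric matrix commuting with $J$. Differentiating \eqref{inv}
along $P=I+\frac t2g^{-1}\dot g$ gives
\begin{equation}\label{Gg}
 \Big|\frac1\nu\frac{\partial G}{\partial g}:\dot g\Big|
 =|\tr(aSg^{-1}\dot g)|\le C|\dot g|\big(T+\sqrt{TQ}\big).
\end{equation}

\begin{lemma}\label{lem-basic}
For a bounded constant vector $p_0$,
\begin{equation}\label{grad}
 \cL|Du-p_0|^2\ge Q-CT .
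\end{equation}
In case {\rm(A)}, if $\ul u$ is a comparison function, then $\rho=\ul u-u$
satisfies
\begin{equation}\label{barrier}
 \cL\rho\ge\theta T-C
\end{equation}
with $\theta>0$ and $C$ depending only on the known data.
\end{lemma}

\begin{proof}
Differentiating the equation and using \eqref{Gg}, we find
$|\cL D_ku|\le C(T+\sqrt{TQ})$. Hence $\cL|Du-p_0|^2\ge2Q-C(T+\sqrt{TQ})$, which
gives \eqref{grad}.

Let $\ul S=D^2\ul u+X(x,u,D\ul u)$. The concavity of $X$ gives
$\cL\rho\ge a:(\ul S-S)-C$. By \eqref{comp} and the concavity of $G$, for a small
fixed $\theta'>0$ we have
$a:(\ul S-\theta'g-S)\ge G(\ul S-\theta'g,g)-\psi_1\ge-C$.
\end{proof}

Our basic objects are
\[ \Psi(x,y)=u(x+y)-u(x)-Du(x)\cdot y,\qquad q=Du(x+y)-Du(x). \]
Thus $D_y\Psi=q$ and $D_x\Psi=q-D^2u(x)y$. For a function $\Theta(x,y)$ and a
matrix $A$ we set
\[ \cL_A\Theta(x,y)=a(x):D_z^2\big[\Theta(z,y+A(z-x))\big]_{z=x}
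   +b(x)\cdot D_x\Theta(x,y). \]
The quantities $a,b,\nu,T,Q$ are always evaluated at the base point $x$.

\begin{lemma}\label{lem-key}
Suppose that $A$ commutes with $J$, that $|A|\le\frac12$, and that
$(I+A)^Tg(x+y)(I+A)=g(x)$. Then
\[ \cL_A\Psi\ge-C\Big\{|q|^2+\sqrt T|A|_a|q|+T\big(|\Psi|+|y||q|\big)
   +(|y|+|A|)^2(T+Q)\Big\}. \]
\end{lemma}

\begin{proof}
Put $P_t=I+tA$, $x_t=x+ty$, $u_t=u(x_t)$ and $p_t=Du(x_t)$. With $a$ and $\nu$
frozen at $x$, define
\[ H(P,z,u,p)=a:P^TX(z,u,p)P-\nu^{-1}\psi(z,u,p), \]
\[ h_1(t)=a:P_t^TS(x_t)P_t-\nu^{-1}\psi[u](x_t),\qquad
   h_2(t)=H(P_t,x_t,u_t,p_t). \]
Write $Rh=h(1)-h(0)-h'(0)$. The function $\Psi(z,y+A(z-x))$ is obtained by
applying $R$ to $t\mapsto u(x_t+P_t(z-x))$. Hence
\begin{equation}\label{split}
 \cL_A\Psi=Rh_1-Rh_2+b\cdot(q-D^2u(x)y).
\end{equation}

By \eqref{inv}, $G(P_1^TS(x_1)P_1,g(x))=\psi[u](x_1)$. So the concavity of $G$
gives
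\begin{equation}\label{conc}
 h_1(1)\ge h_1(0).
\end{equation}
The matrices $g_t=P_t^Tg(x_t)P_t$ satisfy $g_1=g_0$ and
$|g_t''|\le C(|y|+|A|)^2$, so $|g_0'|\le C(|y|+|A|)^2$. Differentiate
$G(P_t^TS(x_t)P_t,g_t)=\psi[u](x_t)$ at $t=0$ and use \eqref{Gg} to bound
$h_1'(0)$. Together with \eqref{conc} this yields
\[ Rh_1\ge-C(|y|+|A|)^2(T+Q). \]

We estimate $h_2(1)-h_2(0)$ by changing $p$ first. In both cases (A) and (B) we
have $H_{pp}\le C$. Therefore
\[ H(I,x,u_0,p_1)-H(I,x,u_0,p_0)\le b\cdot q+C|q|^2 . \]
All second derivatives of $H$ are $O(T)$, so
\[ H(P_1,x_1,u_1,p_1)-H(I,x,u_0,p_1)
   =H_P(A)+H_z\cdot y+H_u(u_1-u_0)+O\big(T(|y|+|A|)^2\big), \]
with the derivatives taken at $(I,x,u_0,p_1)$. Here $H_P(A)=2\tr(aXA)$. Replacing
$p_1$ by $p_0$ in these derivatives thus causes an error of at most
$C\sqrt T|A|_a|q|+CT|y||q|$. Finally,
\[ h_2'(0)=H_P(A)+H_z\cdot y+H_u\,p_0\cdot y+b\cdot D^2u(x)y, \]
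with the derivatives taken at $(I,x,u_0,p_0)$. It follows that
\[ Rh_2\le b\cdot(q-D^2u(x)y)+H_u\Psi
   +C\big\{|q|^2+\sqrt T|A|_a|q|+T|y||q|+T(|y|+|A|)^2\big\}. \]
Substitution in \eqref{split} completes the proof.
\end{proof}

We apply Lemma~\ref{lem-key} in two ways. The first is to an average of $\Psi$.
By a {\em kernel} we mean a function $\chi=\chi_0^2$ with $\int\chi=1$, where
$\chi_0\in C^\infty(\bfR^{2n})$ is positive in $B_1$ and zero outside. It need not
be radial.

\begin{lemma}\label{lem-avg}
Let $\chi$ be a kernel, let $r>0$ be small, and let $\varpi\ge r$. Suppose that
$|q(x,ry)|\le\varpi$ for $|y|\le1$. Put
\[ v(x,y)=\frac{\Psi(x,ry)}{r\varpi},\qquad V(x)=\int(v^2+2v)\chi\,dy, \]
\[ \cD=\int|q(x,ry)|^2\chi\,dy,\qquad
   \cE=\int|D_xv|_a^2\chi\,dy
      =\frac1{\varpi^2}\int\Big|\frac{q(x,ry)}r-D^2u(x)y\Big|_a^2\chi\,dy . \]
Then $|V|\le3$, $|DV|_a^2\le16\cE$, and
\[ \cL V\ge\frac12\cE-\frac{C\cD}{r\varpi}-C(T+Q), \]
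where $C$ depends on $\chi$ but not on $r$ or $\varpi$.
\end{lemma}

\begin{proof}
We have $|D_yv|\le1$ and $|v|\le1$, which gives the first two assertions. Take
$A=g(x+ry)^{-1/2}g(x)^{1/2}-I$. The matrix $\hat A=A/r$ is bounded, with its first
two derivatives in $y$. In the rescaled variable $y$ the function
$\Theta=(1+v)^2$ satisfies
\begin{equation}\label{LA}
 \cL_{\hat A}\Theta=\cL\Theta+2a^{ij}\hat A_i^k\Theta_{x_jy_k}
   +a^{ij}\hat A_i^k\hat A_j^l\Theta_{y_ky_l},
\end{equation}
where $\cL$ acts on $x$. Since $0\le1+v\le2$, Lemma~\ref{lem-key} gives
\[ \cL_{\hat A}\Theta=2(1+v)\cL_{\hat A}v+2|D_xv+\hat A^TD_yv|_a^2
   \ge|D_xv|_a^2-\frac{C|q|^2}{r\varpi}-C(T+Q). \]
Multiply \eqref{LA} by $\chi$, and integrate the last two terms by parts in $y$.
As $|D_y(\hat A\chi)|\le C\chi_0$, their contribution is in absolute value at most
\[ C\sqrt T\int|D_xv|_a\chi_0\,dy+CT\le\frac12\cE+CT. \qedhere \]
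\end{proof}

The second application is a two point maximum principle. Let
$|y|_x=(y^Tg(x)y)^{1/2}$, and write
\[ d=|y|_x,\qquad \mu=\Psi/d^2 . \]

\begin{lemma}\label{lem-two}
There are constants $c_1>0$ and $C_1\ge1$ with the following property. Let
$\varphi,\zeta\in C^2$, and let $w(t)=w_1t+w_2t^2+w_3t^3\not\equiv0$ with
$w_i\ge0$. Suppose that
\[ \Phi(x,y)=\frac{\Psi(x,y)e^{\varphi(x)}}{w(de^{-\zeta(x)})} \]
has a positive local maximum at $(x,y)$, with $y\ne0$. Suppose also that
$\mu\ge\kappa^2$ and $\kappa^2d\le c_1$ for some $\kappa\ge1+|D\zeta(x)|$. Then,
for some $\gamma\in[1,3]$,
\begin{equation}\label{two}
 \mu+\cL\varphi+\gamma\cL\zeta
 \le C_1\big(T+Q+|D\varphi|_a^2+\sqrt T|D\zeta|_a\big)\quad\text{at }x .
\end{equation}
\end{lemma}

\begin{proof}
After a bounded complex linear change of coordinates we may assume $g(x)=I$. Put
$e=y/d$ and $W(s)=\log w(e^s)$, so that $1\le W'\le3$ and $0\le W''\le1$. Let
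$\gamma=W'(\log d-\zeta(x))$. The conditions $D_y\Phi=0$ and $D_x\Phi=0$ read
\begin{equation}\label{crit}
 q=\gamma\mu y,\qquad q-D^2u(x)y=\Psi\big(-D\varphi+O(\kappa)\big).
\end{equation}
Since $\Psi/d\le C$, the identity
$\gamma\mu e=D^2u\,e+(\Psi/d)(-D\varphi+O(\kappa))$ gives
\[ \mu^2|e|_a^2\le C(Q+|D\varphi|_a^2+\kappa^2T),\qquad
   \mu\le|D^2u|+Ca_*^{-1/2}|D\varphi|_a+C\kappa . \]
Using $\mu\ge\kappa^2$ and \eqref{ell}, we obtain
\begin{equation}\label{first}
 \mu+\kappa^2|e|_a^2\le C(T+Q+|D\varphi|_a^2).
\end{equation}

Next we choose $A$ so that $de^{-\zeta}$ is almost stationary. Let $\eta$ be the
component of $D\zeta(x)$ orthogonal to $e$ and $Je$, and define
\[ Z\xi=(\eta\cdot\xi)e+(J\eta\cdot\xi)Je-(e\cdot\xi)\eta-(Je\cdot\xi)J\eta . \]
The matrix $Z$ is antisymmetric, commutes with $J$, and satisfies $Z^Te=\eta$.
Because $a$ commutes with $J$,
\begin{equation}\label{Z}
 |Z|_a^2=2|\eta|_a^2+2|\eta|^2|e|_a^2,\qquad
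 |D\zeta-\eta|_a\le C\kappa|e|_a .
\end{equation}
Set $Y=\kappa^2|e|_a^2+\sqrt T|D\zeta|_a+T$. Then $\sqrt T|Z|_a\le CY$. Let
\[ A=g(x+y)^{-1/2}\exp(dZ)-I=dZ+O(d), \]
where we used $\kappa^2d\le c_1$. For small $c_1$, Lemma~\ref{lem-key} applies. As
$|q|\le3\mu d$, $|A|\le C\kappa d$ and $\kappa^2\le\mu$, it yields
\begin{equation}\label{LPsi}
 \cL_A\Psi/\Psi\ge-C(\mu+Y+Q).
\end{equation}

Let $s(z)=\log|y+A(z-x)|_z-\zeta(z)$. With $\xi=z-x$, Taylor expansion gives
\[ s+\zeta=\log d+(\eta+l)\cdot\xi+\tfrac12|Z\xi|^2-(\eta\cdot\xi)^2
   +\xi\cdot R_1Z\xi+\xi\cdot R_2\xi+o(|\xi|^2), \]
where the vector $l$ and the matrices $R_1,R_2$ are bounded independently of
$\kappa$. By \eqref{Z}, at $z=x$,
\begin{equation}\label{s}
 |Ds|_a^2\le CY,\qquad
 a:D^2(s+\zeta)\le|Z|_a^2-2|\eta|_a^2+C\sqrt T|Z|_a+CT\le CY .
\end{equation}

The function $\log\Phi(z,y+A(z-x))$ has a local maximum at $z=x$, and
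$D_x\Phi=0$. Therefore
\begin{align*}
 0\ge\cL_A\log\Phi\ge{}&\frac{\cL_A\Psi}\Psi-|D\varphi-\gamma Ds|_a^2
   +\cL\varphi+\gamma\cL\zeta\\
 &-\gamma\,a:D^2(s+\zeta)-|Ds|_a^2-CT .
\end{align*}
Now \eqref{two} follows from \eqref{first}, \eqref{LPsi} and \eqref{s}.
\end{proof}

Let $\mu_*(x)=\max_{|y|_x=1}\frac12y^TD^2u(x)y$. By \eqref{subh}, $\mu_*$ is
comparable to $|D^2u|$ wherever either is large.

\begin{lemma}\label{lem-inf}
Suppose that $\mu_*e^\varphi$ attains its maximum over a compact set only at
interior points, and that $\mu_*>1$ at these points. Then at one of them
\[ \cL\varphi\le C_1(T+Q+|D\varphi|_a^2). \]
\end{lemma}

\begin{proof}
Take $\zeta=0$ and $w(t)=\epsilon^2t+t^2+t^3/\epsilon$. Maximize $\Phi$ for $x$ in
the compact set and $|y|$ at most a small fixed number. Since $\Phi\to0$ as
$y\to0$, the maximum is attained at some $(x_\epsilon,y_\epsilon)$ with
$y_\epsilon\ne0$. Testing with $d=\epsilon^{3/2}$ shows that
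$\liminf_{\epsilon\to0}\max\Phi\ge\max\mu_*e^\varphi$. For the fixed function $u$
we have $\Psi=O(d^2)$, so $y_\epsilon\to0$. At $(x_\epsilon,y_\epsilon)$ we then
have $\Phi\le\mu e^\varphi\le(\mu_*+o(1))e^\varphi$. Thus, along a subsequence,
$x_\epsilon$ tends to a maximum point of $\mu_*e^\varphi$, and $\mu$ tends to the
value of $\mu_*$ there. Apply Lemma~\ref{lem-two} with $\kappa=1$ and pass to the
limit.
\end{proof}

Finally, an upper bound for $\Psi$ controls the oscillation of the gradient.

\begin{lemma}\label{lem-holder}
Let $|x_1-x_2|\le r\le\varpi$. Suppose that $\Psi(x_i,y)\le r\varpi$ for
$|y|\le4r$ and $i=1,2$. Then $|Du(x_1)-Du(x_2)|\le C\varpi$.
\end{lemma}

\begin{proof}
The function $h(z)=r\varpi-\Psi(x_i,z-x_i)$ is nonnegative in $B_{4r}(x_i)$, and
$g^{-1}:D^2h\le C$ by \eqref{subh}. By the weak Harnack inequality
\cite[Theorem 8.18]{GT}, its mean over $B_{2r}(x_i)$ is at most
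$C(h(x_i)+r^2)\le Cr\varpi$. So the tangent planes of $u$ at $x_1$ and $x_2$ both
differ from $u$ by at most $Cr\varpi$ in mean over $B_r(x_1)$. Their slopes
therefore differ by at most $C\varpi$.
\end{proof}

\section{The second order estimates}\label{sec-C2}

Consider a sequence of solutions $u_j$, with $X_j$ and $\psi_j$ varying but with
the same known data. Suppose we are given functions $\rho_j\in C^2$, bounded in
$C^1$, which satisfy \eqref{barrier} with uniform constants. After passing to a
subsequence, $\rho_j\to\rho$ locally uniformly, and the graphs of $du_j$ converge
in the Hausdorff distance. Let $\cP(x)$ be the fibre of the limit over $x$. It is
compact and nonempty, and has two properties.
\begin{itemize}
\item Each $p\in\cP(x)$ is the limit of $Du_j(x_j)$ for some $x_j\to x$.
\item Given $\epsilon>0$, there is a neighborhood of $x$ on which $Du_j$ stays
within $\epsilon$ of $\cP(x)$ for all large $j$.
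\end{itemize}
We call $x$ {\em simple} if $\cP(x)$ is a single point. The {\em blow-up set}
$\cS$ consists of the points having no neighborhood $U$ with
$\limsup_j\sup_U|D^2u_j|<\infty$. It is closed, and points outside it are simple.

\begin{proposition}\label{prop-simple}
If all points $x$ near $x_0$ with $\rho(x)>\rho(x_0)$ are simple, then $x_0$ is
simple.
\end{proposition}

\begin{proof}
Take $x_0=0$ and $\rho(0)=0$, and suppose that $\cP(0)$ has diameter $\ell>0$.
Choose $p^\pm\in\cP(0)$ with $|p^+-p^-|=\ell$, and $x_j^\pm\to0$ with
$Du_j(x_j^\pm)\to p^\pm$. Choose $r=r_j\to0$ with $|x_j^\pm|/r_j\to0$. Along a
subsequence, $(u_j(r_jy)-u_j(0))/r_j$ converges locally uniformly to a function
$U$ with $U(0)=0$. By \eqref{subh}, $U$ is subharmonic for a constant metric. If
$U\le p\cdot y$ in $B_1$, the strong maximum principle gives $U=p\cdot y$ there.
This cannot hold for both $p=p^+$ and $p=p^-$. So we may assume that
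$U(y)>p^+\cdot y$ somewhere in $B_1$.

Let $V_j$ be as in Lemma~\ref{lem-avg}, with $r=r_j$ and
$\varpi=1+2\sup_j\sup|Du_j|$. Then $v_j(x_j^+,y)\to(U(y)-p^+\cdot y)/\varpi$
uniformly. Fix a kernel with nearly all its mass close to a point where this limit
is positive. Then
\[ \lim V_j(x_j^+)=5\delta>0 . \]

Let $B$ be a large constant, to be fixed below. Choose a small $R$ such that
$B(|Du_j-p^-|^2-\ell^2)\le\delta$ on $\bar B_R$ for large $j$. With $B'$ large,
depending on $B$ and $R$, consider
\[ \Xi_j=V_j+B\big(|Du_j-p^-|^2-\ell^2\big)-\frac{3|x|^2}{R^2}+B'\rho_j
   \quad\text{on }\bar B_R\cap\{B'\rho_j\le\delta\}. \]
We have $\Xi_j(x_j^+)\to5\delta$, while $\Xi_j\le2\delta$ where $|x|=R$. Any limit
of points at which $B'\rho_j=\delta$ is simple. So $V_j\to0$ uniformly at such
points, and $\Xi_j\le2\delta+o(1)$ there. Hence, for large $j$, the maximum of
$\Xi_j$ is at least $4\delta$ and is attained at an interior point $z_j$, where
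\begin{equation}\label{Vbig}
 V_j(z_j)\ge2\delta .
\end{equation}

At $z_j$ we have $\cL\Xi_j\le0$. We use Lemmas~\ref{lem-basic} and \ref{lem-avg},
together with
\[ \cE\ge\varpi^{-2}\Big(\frac{a_*\cD}{2r^2}-Q\Big). \]
Take $B'$ so large that $B'\theta T$ absorbs all the negative multiples of $T$.
For large $B$ we obtain
\begin{equation}\label{main}
 \Big(\frac{c_2a_*}r-C_2\Big)\frac{\cD}r+\frac B2Q\le C_3 .
\end{equation}
Here $C_3$ is independent of $j$, and $c_2,C_2>0$ are independent of $j$, $B$, $R$
and $B'$.

Since $\cD\le\varpi^2$, \eqref{main} implies $1+Q\le4C_2\varpi^2/(Br)$ for large
$j$. By \eqref{ell} it follows that $a_*\ge cBr$, with $c$ independent of $B$. Fix
$B$ so that $c_2cB\ge C_2+1$. Returning to \eqref{main}, we find
$\cD\le C_3r\to0$.

Thus $\int|D_yv_j(z_j,y)|^2\chi\,dy\to0$. The functions $v_j(z_j,\cdot)$ are
$1$-Lipschitz and vanish at $0$, and $\chi>0$ in $B_1$. So they tend to $0$
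uniformly in $B_1$. This contradicts \eqref{Vbig}.
\end{proof}

\begin{proposition}\label{prop-max}
The restriction of $\rho$ to $\cS$ has no local maximum.
\end{proposition}

\begin{proof}
Suppose that $0\in\cS$ is a local maximum, with $\rho(0)=0$. Replace $\rho_j$ by
$\rho_j-\epsilon_1|x|^2$, which preserves \eqref{barrier} if $\epsilon_1$ is
small. For small $R$ we then have
\begin{equation}\label{strict}
 \rho\le-\epsilon_1|x|^2\quad\text{on }\cS\cap\bar B_R .
\end{equation}
By Proposition~\ref{prop-simple}, $\cP(0)$ is a single point $p_0$. Decrease $R$
so that $|Du_j-p_0|\le1/(4C_1)$ on $\bar B_R$ for large $j$.

\smallskip
{\em Step 1. For every $\alpha\in(0,1)$, the $u_j$ are bounded in $C^{1,\alpha}$
near $0$.}

Let $\epsilon=(1-\alpha)/3$, $\tau=\epsilon_1R^2/2$ and $B=C_1^2/(2\theta)$. For
$\tau'>0$ put
\[ E_j=\{x\in\bar B_R:-\tau\le\rho_j\le\tau'\},\qquad
   \hat\rho_j=\frac{e^{B\rho_j}-e^{-B\tau}}{e^{B\tau'}-e^{-B\tau}} . \]
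Then $0\le\hat\rho_j\le1$ on $E_j$. Fix $\tau'$ small. There is then a
neighborhood $U$ of $0$ with $U\subset E_j$ and $\hat\rho_j\ge1-\epsilon$ on $U$
for all large $j$. For a large parameter $\kappa$, consider the function $\Phi$ of
Lemma~\ref{lem-two} with
\[ \varphi=2C_1|Du_j-p_0|^2,\qquad \zeta=\kappa\hat\rho_j,\qquad
   w(t)=t+\kappa^3e^{2\kappa}t^2, \]
on the set $x\in E_j$, $0<d\le\kappa^{-3}$. We have $0\le\varphi\le1$,
$|D\varphi|_a^2\le Q$, and
\begin{equation}\label{weight}
 w(de^{-\zeta})=e^{-\kappa\hat\rho_j}d+\kappa^3e^{2\kappa(1-\hat\rho_j)}d^2
 \ge\kappa^3d^2 .
\end{equation}
We claim that $\Phi\le C$ for $\kappa\ge\kappa_0$ and $j\ge j_0$, where $C$,
$\kappa_0$ and $j_0$ are independent of $\kappa$ and $j$.

Since $\Phi\to0$ as $d\to0$, it suffices to consider a positive maximum $(x,y)$.
If $d=\kappa^{-3}$ or $\rho_j(x)=-\tau$, then $w\ge d$, and the claim follows from
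the gradient bound. If $|x|=R$ or $\rho_j(x)=\tau'$, then by \eqref{strict} $x$
lies in a fixed compact set disjoint from $\cS$. So $\Psi\le Cd^2$, and the claim
follows from \eqref{weight}.

Otherwise the maximum is interior, and by \eqref{weight} we need only exclude
$\mu\ge\kappa^3$. In that event Lemma~\ref{lem-two} applies, with $C\kappa$ in
place of $\kappa$. Together with \eqref{grad} it gives
\[ \mu+\gamma\cL\zeta-C_1\sqrt T|D\zeta|_a\le CT . \]
By \eqref{barrier} and the choice of $B$,
\[ \gamma\big(\cL\rho_j+B|D\rho_j|_a^2\big)-C_1\sqrt T|D\rho_j|_a
   \ge\frac\theta2T-C . \]
Hence $\mu+c\kappa T\le CT+C\kappa$. For large $\kappa$ this contradicts
$\mu\ge\kappa^3$, and the claim is proved.

Given $x\in U$ and a small $y$, we take $\kappa=\log(1/d)$ and obtain
\[ \Psi(x,y)\le C\big(d^{2-\epsilon}+|\log d|^3d^{2-2\epsilon}\big)
   \le Cd^{1+\alpha}. \]
Lemma~\ref{lem-holder}, with $\varpi=Cr^\alpha$, completes Step 1.

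\smallskip
{\em Step 2. The Hessians are bounded near $0$.}

Fix $\alpha$ with $\alpha/(1-\alpha)>m$, and $R'$ such that Step 1 holds on
$B_{2R'}$. Let $x_j$ maximize $(R'-|x|)|D^2u_j|$ on $\bar B_{R'}$, and put
$\cM=|D^2u_j(x_j)|$. Since $0\in\cS$, we have $(R'-|x_j|)\cM\to\infty$ along a
subsequence. So $|D^2u_j|\le2\cM$ on $\bar B_{1/\cM}(x_j)$ for large $j$.

Let $V$ be as in Lemma~\ref{lem-avg}, with a fixed kernel and
\[ r=\cM^{-1/(2-2\alpha)},\qquad \varpi=C_4r^\alpha=C_4r\cM^{1/2}. \]
Here $C_4\ge1$ is the H\"older constant from Step 1. On $\bar B_{1/\cM}(x_j)$ put
\[ \varphi=\epsilon_2V-B''\cM^2|x-x_j|^2,\qquad \epsilon_2=1/(128C_1). \]
Recall that $|V|\le3$. If $B''$ is a large fixed constant, $\mu_*e^\varphi$
attains its maximum only at interior points, and there $\mu_*\ge c\cM$. On this
ball $Q\le C\cM^2T$ and $\cD/(r\varpi)\le C_4\cM^{1/2}$. So Lemma~\ref{lem-avg}
gives
\[ \cL\varphi\ge\frac{\epsilon_2}2\cE-C\cM^2T,\qquad
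   |D\varphi|_a^2\le32\epsilon_2^2\cE+C\cM^2T . \]
By Lemma~\ref{lem-inf} and \eqref{ell}, at some maximum point
\[ \cE\le C\cM^2T\le Ca_*\cM^{m+2}. \]
But at this point $|D^2u_j|\ge c\cM$, whereas $|q|/r\le C_4\cM^{1/2}$. Therefore
\[ \cE\ge ca_*\cM^2\varpi^{-2}\ge ca_*\cM^{2+\alpha/(1-\alpha)} . \]
This is a contradiction as $\cM\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-pog}]
If the estimate fails, there are solutions $u_j$, comparison functions $\ul u_j$
and points $z_j$ with $(\ul u_j-u_j)(z_j)\ge\epsilon$ and
$|\nabla^2u_j(z_j)|\to\infty$. The functions $\rho_j=\ul u_j-u_j$ satisfy
\eqref{barrier}, and $\rho_j\le C\operatorname{dist}(\cdot,\partial\Omega)$. So
$\cS\cap\{\rho\ge\epsilon\}$ is a nonempty compact subset of $\Omega$. Thus $\rho$
attains its maximum on $\cS$, contrary to Proposition~\ref{prop-max}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-int}]
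If the estimate fails, some sequence of solutions has a blow-up point
$x_0\in\bar B_{r/2}$. In case (B) we have $T\le C$, so $\rho_j=-|x-x_0|^2$
satisfies \eqref{barrier}. This contradicts Proposition~\ref{prop-max}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-beta}(i)]
In case (B) the constants above depend on $F$ only through $c_0$, and on $g$ only
through $C^2$ bounds for $g$ and $g^{-1}$. So $F$ and $g$ may also vary along the
sequence, and the constant in Theorem~\ref{th-int} has the same dependence.

For $x_0\in B_{r/2}$, consider $(u(x_0+rx)-u(x_0))/r$ on a coordinate ball of
fixed radius. It solves an equation with operator $rF(\lambda/r)$ and metric
$g(x_0+rx)$, whose lower order terms $rX$ and $r\psi$ are bounded in $C^2$. By
Lemma~\ref{lem-unif}, this operator satisfies $(H_1)$ on the levels
$[r\psi_0,r\psi_1]$ with $c_0$ independent of $r$. Hence $r|D^2u(x_0)|\le C$.
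\end{proof}

\section{Global estimates}\label{sec-bd}

We now assume (A) and $|\nabla^2u|\le C$ on $\partial M$, and show that
Proposition~\ref{prop-max} holds at boundary points as well. Near such a point
$M$ is a smooth domain in a holomorphic chart. We extend $g$, $X$ and $\psi$
across $\partial M$ with bounded $C^2$ norms. The concavity of $X$ was used only at
the base point, so the extension need not preserve it.

\begin{lemma}\label{lem-ext}
Locally, $u$ has a $C^{1,1}$ extension to an exterior collar of uniform width with
the following properties.
\begin{enumerate}
\item[(i)] In the open collar the extension is $C^2$ and $|D^2u|\le C$.
\item[(ii)] Inequality \eqref{conc} holds when $x\in M$ and $x+y$ is in the open
collar.
\item[(iii)] Near $\partial M$ the extension lies above any given $C^3$ extension
of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose smooth coordinates $(s,t)$ with $M=\{t<0\}$. Let $h(s,t)$ be the
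mollification in $s$, at scale $Bt$, of the uniformly Lipschitz function
$u_t(s,0)$. Then
\[ |h_s|+t|h_{st}|\le C,\qquad t|h_{ss}|\le C/B,\qquad |h_t|+t|h_{tt}|\le CB . \]
For $t>0$ set $u(s,t)=u(s,0)+th(s,t)+B't^2$. This is a $C^{1,1}$ extension, and
\[ u_{ss}(s,t)=u_{ss}(s,0)+O(1/B),\qquad u_{st}=O(1),\qquad u_{tt}=2B'+O(B). \]
Given $\epsilon>0$, choose $B$ and then $B'$ large. This gives (i) and (iii). It
also gives, in the holomorphic chart and on a collar of uniform width,
\[ S(x')\ge S(\bar x)+Dt\otimes Dt-\epsilon I,\qquad
   x'=(s,t),\quad\bar x=(s,0). \]

By \eqref{levels}, the eigenvalues $\lambda(\fg[u])(\bar x)$ lie in a fixed compact
subset of $\Gamma_F$, and there $F_i\ge c$ by \eqref{H}. Choose $\delta\in(0,1)$
small, and then $\epsilon$ and the width of the collar much smaller. The matrix
$\tilde S=S(\bar x)+\delta\,Dt\otimes Dt-\epsilon I$ is then admissible, and
$G(\tilde S,g(x'))\ge\psi[u](x')$. By concavity, \eqref{conc} holds with
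$\tilde S$ in place of $S(x')$. Since $S(x')\ge\tilde S$ and $a>0$, (ii) follows.
\end{proof}

We form $\Psi$ with this extension, keeping the base point $x$ in $\bar M$. In
Lemma~\ref{lem-key} the equation at $x+y$ was used only through \eqref{conc}. So
that lemma holds for $x\in M$ and $x+y\notin\partial M$. As $\partial M$ has
measure zero and $u\in C^{1,1}$, Lemma~\ref{lem-avg} holds for $x\in M$.
Lemma~\ref{lem-two} also holds for $x\in M$. Indeed, if $x+y\in\partial M$, we
replace the extension near $x+y$ by a $C^3$ one. By (iii) this preserves the local
maximum, and the equation holds at $x+y$. Lemma~\ref{lem-holder} remains valid
because \eqref{subh} holds almost everywhere.

\begin{proof}[Proof of Theorem~\ref{th-global}]
Suppose that the estimate fails along a sequence $u_j$, and let
$\rho_j=\ul u_j-u_j$. Define $\rho$, $\cP$ and $\cS$ on $\bar M$ as in
Section~\ref{sec-C2}. We may also assume that $du_j$ converges uniformly on
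$\partial M$, where it is uniformly Lipschitz. The function $\rho$ attains its
maximum on the nonempty compact set $\cS$. By Proposition~\ref{prop-max} it does
so at a point of $\partial M$, which we take as the origin. We repeat the
arguments of Section~\ref{sec-C2} with base points in $\bar M$. In each of the
three maximum principles we must deal with a maximum on $\partial M$.

In Proposition~\ref{prop-simple}, take $p^-=\lim Du_j(0)$. Let $p^+$ be a point of
$\cP(0)$ farthest from $p^-$, and put $\ell=|p^+-p^-|$. By
Lemma~\ref{lem-ext}(i), $U=p^-\cdot y$ on a half space. So if $\ell>0$, then
$U>p^+\cdot y$ somewhere in $B_1$, as required. The same bound on the extension
shows that $V_j$ still tends to $0$ along points converging to a simple boundary
point. At the maximum of $\Xi_j$ we have $B(|Du_j-p^-|^2-\ell^2)\ge-3$. Taking
$B\ge6/\ell^2$, we get $|Du_j-p^-|^2\ge\ell^2/2$ there. On the other hand,
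$|Du_j-p^-|\le CR+o(1)$ on $\partial M\cap\bar B_R$. So for small $R$ the maximum
is not on $\partial M$, and the proof goes through.

In Step 1 of Proposition~\ref{prop-max}, suppose that $\Phi$ has a positive
maximum at $(x,y)$ with $x\in\partial M$, and that none of the other constraints
is active. Normalize $g(x)=I$. The variable $y$ is free, so $q=\gamma\mu y$. If
$x+y\notin M$, then $|q|\le Cd$ by Lemma~\ref{lem-ext}(i), and $\mu\le C$. If
$x+y\in M$, there is a unit vector $e'$ pointing into $M$ at $x$ with
$e'\cdot y\ge d/2$. Since $D^2u_j(x)$ and $D\varphi(x)$ are bounded,
\[ 0\ge e'\cdot D_x\log\Phi\ge\frac{e'\cdot(q-D^2u_j(x)y)}\Psi-C\kappa
   \ge\frac1d\Big(\frac12-\frac C\mu\Big)-C\kappa . \]
As $d\le\kappa^{-3}$, we again get $\mu\le C$. In both cases $\Phi\le C$ by
\eqref{weight}. So $Du_j$ is bounded in $C^\alpha$ near $0$ in $\bar M$. By
Lemma~\ref{lem-ext}(i) the same is true in a full neighborhood of $0$.

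In Step 2 we intersect all balls with $\bar M$. Since $\mu_*\le C$ on
$\partial M$ while $\cM\to\infty$, the maximum of $\mu_*e^\varphi$ is not attained
on $\partial M$. We reach the same contradiction as before.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor} and Theorem~\ref{th-beta}(iii)]
Since $\beta_\Gamma\ge0$, Lemma~\ref{lem-sigma} gives $(H_k)$ both for $\beta=0$
and for $\beta=\beta_\Gamma$. For \eqref{sigmak} in $\Omega\subset B_R\subset\bfC^n$
use the comparison function $\ul u=\epsilon(|z|^2-R^2)/(2R^2)$. It satisfies
$-\epsilon/2\le\ul u\le0$.

For $\Omega\subset\bfR^n$, regard $u$ as a function on the flat manifold
$\Omega+\sqrt{-1}\,(\bfR^n/\mathbb Z^n)$ which depends only on
$x=\operatorname{Re}z$. Then $(u_{i\bar j})=\frac14D^2u$, and we use the same
$\ul u$ with $|x|$ in place of $|z|$.
\end{proof}

\section{The limiting case and counterexamples}\label{sec-ex}

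The examples below are variants of the classical one of Heinz and Lewy. For real
quotient equations, counterexamples with a gradient term on the right hand side
were given in \cite{GRW}.

We work on $\bfC^n$ with $\omega=\sqrt{-1}\sum dz_i\wedge d\bar z_i$ and
$z_1=x_1+\sqrt{-1}y_1$. Let $h$ be smooth on $[0,\infty)$, with $h'<0$ and
$h(\infty)=0$. For small $\epsilon>0$ solve
\begin{equation}\label{ode}
 \phi''=4h^{-1}(\epsilon^2+\phi'^2),\qquad \phi(0)=\phi'(0)=0 .
\end{equation}
This is an autonomous equation for $\phi'$, with equilibria at
$\pm(h(0)-\epsilon^2)^{1/2}$. So $\phi$ is smooth and convex on all of $\bfR$. The
functions $u=\phi(x_1)+\epsilon y_1$ satisfy
\begin{equation}\label{family}
 h(u_{1\bar1})=|Du|^2<h(0),\qquad u(0)=0,\qquad
 u_{1\bar1}(0)=h^{-1}(\epsilon^2)\to\infty
\end{equation}
as $\epsilon\to0$, and all other $u_{i\bar j}$ vanish.

\begin{proof}[Proof of Theorem~\ref{th-beta}(ii)]
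Let $\beta=\beta_\Gamma$, so that $v_\beta\in\partial\Gamma$. If $\beta=K/(n-K)$,
the components of $v_\beta$ add up to zero. The convex cone generated by its
permutations is then the hyperplane $\partial\Gamma_1$, which forces
$\Gamma=\Gamma_1$. Hence $\beta<K/(n-K)$.

For $t\ge0$ we have $te_1+s\one\in\Gamma_F$ exactly when $s>0$. By
Lemma~\ref{lem-unif}, $F(te_1+s\one)$ is nondecreasing in $t$ and in $s$. By
\eqref{levels}, \eqref{growth} and concavity, there is a unique $s(t)>0$ with
\[ F(te_1+s(t)\one)=\psi_0, \]
and $\sum F_j>0$ at this point. The function $s$ is smooth, convex and
nonincreasing. Let $s_\infty\ge0$ be its limit.

If $s'<0$ everywhere, take $h=s-s_\infty$ and
\begin{equation}\label{Xex}
 X=(s_\infty+|Du|^2)\,\omega .
\end{equation}
The functions \eqref{family} then have
$\lambda(\fg[u])=u_{1\bar1}e_1+s(u_{1\bar1})\one$, so they are the required
solutions. Otherwise $s=s_\infty$ on some interval $[t_1,\infty)$. In that case
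take $X=t_1\sqrt{-1}\,dz_1\wedge d\bar z_1+s_\infty\omega$ and
$u=(x_1^2+\epsilon^2)^{1/2}$.
\end{proof}

\begin{remark}\label{rem-rank}
Along the curve above, $F_1/\sum F_j=-s'(t)\to0$. So the equation is not uniformly
elliptic for $\beta=\beta_\Gamma$. The hypotheses of \cite{GGQ} give uniform
ellipticity for $\beta=0$, and therefore imply $\beta_\Gamma>0$. For
$f=\sigma_k^{1/k}$ we have $\beta_\Gamma>0$ exactly when $k\le\binom{n-1}{K-1}$.
For these operators the rank condition is thus necessary for a purely interior
estimate with arbitrary $X$.
\end{remark}

\begin{remark}
The concavity of $X$ cannot be dropped from Theorem~\ref{th-pog}. Let
$f=\sigma_k^{1/k}$ with $k\ge2$, and $\beta=\beta_\Gamma$. Then $(H_k)$ holds and
$s'<0$, so \eqref{family} solves the equation with $X$ given by \eqref{Xex}. Fix
$0<b<h(0)^{1/2}$. By \eqref{ode}, $bx_1-\phi(x_1)\le C$ uniformly for small
$\epsilon$. On $\Omega=\{|z|<b/(4\delta)\}$ let $\ul u=bx_1+\delta(1-|z|^2)$. Since
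$|D\ul u|\ge b/2$, this is a comparison function when $\delta<b^2/4$. On
$\partial\Omega$,
\[ \ul u-u\le C+\delta+\frac{\epsilon b}{4\delta}-\frac{b^2}{16\delta}<0 \]
if $\delta$ is small and fixed and $\epsilon\le b/8$. Yet $(\ul u-u)(0)=\delta$,
and $u_{1\bar1}(0)$ is unbounded.
\end{remark}

\begin{remark}
The exponent in the first inequality of \eqref{H} is sharp. Let $K=1$, $\beta=0$
and $\delta>0$, and take $f=(\sum\lambda_i^{-\delta})^{-1/\delta}$ on $\Gamma_n$.
Then $f_i=(f/\lambda_i)^{1+\delta}\le1$, so
\[ (1+|\lambda|)^{1+\delta}f_i\ge c_0\Big(1+\sum f_j\Big)
   \quad\text{on }\{f\ge\psi_0\}. \]
With $h(t)=(1+t)^{-\delta}$, the functions \eqref{family} solve
\[ f(\lambda(\omega+\ddbar u))=(n-1+|Du|^2)^{-1/\delta}. \]
So the conclusion of Theorem~\ref{th-int} fails. The conclusion of
Theorem~\ref{th-pog} fails as well, as one sees by taking $\ul u=1-|z|^2/2$ on
$\{|z|<4\}$.
\end{remark}

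\end{document}
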